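\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\def\rme{{\rm e}}
\def\rmi{{\rm i}}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\bk{\mathbf k}
\def\cE{\mathcal E}
\def\cJ{\mathcal J}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cU{\mathcal U}

\begin{document}

\title[On the $b$-ary expansions of $\pi$ and of logarithms]{On the $b$-ary expansions of $\pi$ and of linear forms in logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $b\ge2$ be an integer and let $\xi$ be a non-zero real number which is a linear combination, with algebraic coefficients, of logarithms of algebraic numbers. Denote by $p(n)$ the number of distinct blocks of $n$ digits in the $b$-ary expansion of $\xi$. We prove that, for every $C\ge2$, the integers $n$ with $p(n)\le Cn$ lie in $O(C^2\log C)$ dyadic intervals. Thus $p(n)/n$ tends to infinity, and it is infinitely often at least a constant times $(\log n/\log\log n)^{1/2}$. This applies to $\pi$, to $\log(1+\frac1a)$ for every positive integer $a$, and to the values at $1$ of Dirichlet $L$-functions of non-principal real characters.
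\end{abstract}

\maketitle

\section{Introduction and main result}

Fix an integer $b\ge2$. An irrational real number $\xi$ can be written in exactly one way as
$$
\xi=\lfloor\xi\rfloor+\sum_{j\ge1}\frac{a_j}{b^j},\qquad a_j\in\{0,1,\ldots,b-1\}.
$$
The classical irrational constants are all expected to be normal to base $b$, but this has not been proved for any of them. A more modest goal is to bound from below the subword complexity
$$
p(n,\xi,b)=\#\{a_{j+1}a_{j+2}\ldots a_{j+n}:j\ge0\},\qquad n\ge1.
$$
Irrationality gives $p(n,\xi,b)\ge n+1$, while normality would give $p(n,\xi,b)=b^n$. Linear growth is the first important threshold, since Sturmian sequences and sequences generated by finite automata \cite{Co72} have complexity $O(n)$. For algebraic numbers it was crossed by Adamczewski and Bugeaud \cite{AB07}, by means of the Schmidt Subspace Theorem.

\begin{theorem}[Adamczewski and Bugeaud]\label{alg}
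If $\xi$ is a real algebraic irrational number, then $p(n,\xi,b)/n$ tends to infinity with $n$.
\end{theorem}

Bugeaud and Evertse \cite{BE08} showed that such a number satisfies $p(n,\xi,b)\ge n(\log n)^\eta$ infinitely often, for every $\eta<\frac1{11}$. Stephan \cite{St26} has recently replaced $\frac1{11}$ by $\frac12$.

For the classical transcendental numbers, most results come from the irrationality exponent $\mu(\xi)$, that is, the supremum of the $\mu$ for which $|\xi-p/q|<q^{-\mu}$ has infinitely many rational solutions. After a first result of Adamczewski \cite{Ad10}, Bugeaud and Kim \cite{BK17} obtained the following bounds.

\begin{theorem}[Bugeaud and Kim]\label{BK}
If $\mu(\xi)=2$, then
$$
\liminf_{n\to+\infty}\frac{p(n,\xi,b)}n\ge\frac98
\quad\hbox{and}\quad
\limsup_{n\to+\infty}\frac{p(n,\xi,b)}n\ge\frac87.
$$
\end{theorem}

Their method tolerates exponents slightly above $2$, which allowed them to treat $\log(1+\frac1a)$ for large $a$. Bugeaud, Kaneko, and Kim \cite{BKK} raised $\frac87$ to $\frac43$. These results now apply to $\pi$, since $\mu(\pi)=2$ by a theorem of OpenAI \cite{OAI}, and to the non-zero logarithms of positive rational numbers \cite{LJZ,Ch26}. For $\pi$, Yu \cite{Yu1,Yu2} proved an analogue of Ridout's theorem and deduced that the limit superior of $p(n,\pi,b)/n$ is at least $2$.

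All these bounds are linear in $n$, and the irrationality exponent cannot give more. Indeed, $\sum_{k\ge1}2^{-2^k}$ has bounded partial quotients \cite{Sh79}, while its binary expansion has complexity $O(n)$.

We consider the real numbers of the form
\begin{equation}\label{form}
\xi=\beta_1\log\alpha_1+\cdots+\beta_k\log\alpha_k\ne0,
\end{equation}
where the $\alpha_j$ and $\beta_j$ are non-zero complex algebraic numbers and the determinations of the logarithms are arbitrary. They are transcendental, by Baker's theorem. Our main result gives for them both the conclusion of Theorem \ref{alg} and the exponent $\frac12$.

\begin{theorem}\label{main}
Let $b\ge2$ be an integer and $\xi$ a real number of the form \eqref{form}. There is a constant $c$ such that, for every $C\ge2$, at most $c\,C^2\log C$ of the intervals $[2^j,2^{j+1})$, $j\ge0$, contain an integer $n$ with $p(n,\xi,b)\le Cn$. In particular,
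\begin{equation}\label{super}
\lim_{n\to+\infty}\frac{p(n,\xi,b)}n=+\infty
\end{equation}
and
\begin{equation}\label{half}
\limsup_{n\to+\infty}\frac{p(n,\xi,b)}n\Bigl(\frac{\log\log n}{\log n}\Bigr)^{1/2}>0.
\end{equation}
Moreover, for every $\eta<\frac12$, we have $p(n,\xi,b)>n(\log n)^\eta$ for all $n$ outside a set of logarithmic density zero.
\end{theorem}

The following special case of \eqref{super} deserves a separate statement.

\begin{theorem}
Let $b\ge2$ and $a\ge1$ be integers. The $b$-ary expansions of $\pi$ and of $\log(1+\frac1a)$ cannot be generated by a finite automaton.
\end{theorem}

Section 2 contains the Diophantine statement behind Theorem \ref{main}, and Section 3 contains the proofs. They do not use the Subspace Theorem. The only tools taken from elsewhere without proof are standard facts on algebraic groups and on ample line bundles.

\section{A further result, comments, and examples}

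Following \cite{BK19}, let $r(n,\xi,b)$ be the length of the shortest prefix of $a_1a_2\ldots$ in which some block of length $n$ occurs twice. It is shown in \cite{BK17} that $\mu(\xi)=2$ forces the limit superior of $r(n,\xi,b)/n$ to be at least $\frac{15}7$. For the numbers \eqref{form}, early repetitions are much rarer.

\begin{theorem}\label{rep}
Let $b\ge2$ be an integer and $\xi$ a real number of the form \eqref{form}. There is a constant $c$ such that, for every $C\ge2$, at most $c\,C^3(\log C)^2$ of the intervals $[2^j,2^{j+1})$ contain an integer $n$ with $r(n,\xi,b)\le Cn$. In particular, $r(n,\xi,b)/n$ tends to infinity with $n$.
\end{theorem}

A repetition yields a rational approximation to $\xi$ whose denominator is a difference of two powers of $b$. Theorems \ref{main} and \ref{rep} follow from a bound for the number of such approximations of a given shape. We write $\|\cdot\|$ for the distance to the nearest integer.

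\begin{theorem}\label{dioph}
Let $b\ge2$ be an integer and $\xi$ a real number of the form \eqref{form}. There are positive constants $c_1,c_2$ with the following property. Let $0<\eps\le\frac12$ and $\eps\le\rho\le1$. Let $(w_i,\ell_i)$, $1\le i\le M$, be pairs of integers such that $1\le\ell_i\le w_i$,
\begin{equation}\label{hyp}
|\ell_i-\rho w_i|\le c_1\eps w_i,\qquad
\bigl\|(b^{w_i}-b^{w_i-\ell_i})\xi\bigr\|\le b^{-\eps w_i},
\end{equation}
and $w_{i+1}\ge(1+\eps)w_i$ for $i<M$. Then $M\le c_2\,\eps^{-2}\log(1/\eps)$.
\end{theorem}

Our proof builds on \cite{OAI}. From that paper we take the use of Laurent's interpolation determinants \cite{La91} with one additive variable for each approximation, the weighted jets, the truncation of the logarithm, and the passage from an inequality on curves to an interpolation theorem through a blow-up. The idea that such a determinant gains a large power of $b$, when the denominators are powers of $b$, is due to Yu \cite{Yu1}. Treating the two powers of $b$ in \eqref{hyp} as separate coordinates goes back to \cite{ABL}, and sorting the approximations by their shape is as in \cite{BE08}.

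We add two ingredients. First, each of the two powers of $b$ receives its own torus, and the determinant is estimated at the archimedean places and at those dividing $b$ by means of a filtration with three steps. The contributions of the shape $\rho$ then cancel in the product formula. Second, we prove an interpolation theorem, Theorem \ref{interp}, in which consecutive weights need only differ by a factor $1+\eps$, whereas they are very widely separated in \cite{OAI}. This lets us use about $C$ repetitions at each scale instead of one, and it is responsible for the exponent $\frac12$. Its proof adds a curve to itself until it fills a coset of an algebraic subgroup. For earlier links between Seshadri constants and algebraic subgroups, see \cite{NR,FN}.

\medskip

Here are some numbers of the form \eqref{form}. We have $\pi=-\rmi\log(-1)$. For integers $0<s<t$, the numbers
$$
\log\Bigl(1+\frac st\Bigr)\quad\hbox{and}\quad
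\sqrt{t^2-s^2}\,\arcsin\frac st=-\rmi\sqrt{t^2-s^2}\,\log\frac{\sqrt{t^2-s^2}+\rmi s}{t}
$$
were treated in \cite{BK17} when $t$ is large in terms of $s$. No such restriction is needed here. Theorems \ref{main} and \ref{rep} require no information on $\mu(\xi)$. They apply equally to $\log\frac{1+\sqrt5}2$, to $\pi+\sqrt2\log3$, and to $L(1,\chi)$ for every non-principal real Dirichlet character $\chi$.

\section{Proofs}

The constants implied by $O(\cdot)$ depend only on $b$ and on the expression \eqref{form}. A dot denotes the standard bilinear product, and functions of one variable are applied to vectors coordinatewise. We first rewrite $\xi$ in a way adapted to all the embeddings of a number field.

\begin{lemma}\label{pres}
There are a Galois number field $E\subset\C$, of degree $d$ say, and a basis $\omega=(\omega_1,\ldots,\omega_d)$ of $E$ over $\Q$ with the following property. For every $\tau$ in ${\rm Gal}(E/\Q)$, there exist $\gamma_\tau\in(E^\times)^d$ and $\lambda_\tau\in\C^d$ such that
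$$
\exp(\lambda_\tau)=\tau(\gamma_\tau)\quad\hbox{and}\quad\tau(\omega)\cdot\lambda_\tau=\xi.
$$
\end{lemma}

\begin{proof}
Let $E$ contain the $\alpha_j$ and the $\beta_j$. Choose $\omega$ so that its $\Z$-span contains all the conjugates of the $\beta_j$. Given $\tau$, write $\beta_j=\sum_l n_{jl}\tau(\omega_l)$ with $n_{jl}\in\Z$. Take $\lambda_\tau=(\sum_j n_{jl}\log\alpha_j)_{1\le l\le d}$ and $\gamma_\tau=\tau^{-1}(\exp\lambda_\tau)$.
\end{proof}

We now fix the parameters for the proof of Theorem \ref{dioph}. Let $c_1\le1/(4d+3)$ be a small positive number, to be chosen at the end of the proof. Let $A$ be large in terms of $c_1$, $\xi$, and $d$. Set
$$
K=\lceil\eps^{-A/\eps}\rceil,\qquad L=\log K,\qquad
m=\Bigl\lceil\frac{(4d+2)L}{c_1\eps}\Bigr\rceil,\qquad\cE=c_1\eps L.
$$
We have $\eps L\ge A\log(1/\eps)$ and $\log m=O(\log(A/(c_1\eps)))$. Hence $A$ can be chosen, independently of $\eps$, so that
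\begin{equation}\label{par}
m>2^{4d+3},\qquad\log m\le\cE,\qquad b^{-K}<|\xi|/2.
\end{equation}
In particular, $m^{4d+3}\le K$. Put
$$
\Sigma=\Bigl\{\prod_\tau\gamma_\tau^{s_\tau}:s_\tau\in\Z,\ 0\le s_\tau<K\Bigr\}\subset(E^\times)^d,
\qquad\kappa=|\Sigma|\,K^d\le K^{2d}.
$$
Choose a positive rational number $\theta$ such that
\begin{equation}\label{theta}
m^{4d+2}K\kappa^2\le\theta^{-m}\le2m^{4d+2}K\kappa^2,
\end{equation}
and set $\theta_1=2^{1/m}\theta$. Then $\theta^{-m}\le K^{4d+2}$, and so
\begin{equation}\label{theta2}
(1+\eps)^{-1}\le\rme^{-c_1\eps}\le\theta<\theta_1<1.
\end{equation}

Only $O(L/\eps)$ of the pairs in Theorem \ref{dioph} have $w_i<K^{4d+3}$. Once $c_1$ and $A$ are fixed, both $L/\eps$ and $m$ are at most a constant times $\eps^{-2}\log(1/\eps)$. It is therefore enough to derive a contradiction from the existence of $m$ pairs as in that theorem with
\begin{equation}\label{w1}
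w_1\ge K^{4d+3}\ge m\theta^{-m}.
\end{equation}
Assume that they exist. Let $p_i$ be an integer nearest to $(b^{w_i}-b^{w_i-\ell_i})\xi$, and set
$$
\eta_i=b^{-\ell_i},\qquad\zeta_i=p_ib^{-w_i},\qquad\delta_i=\zeta_i-(1-\eta_i)\xi.
$$
Then $|\delta_i|\le b^{-(1+\eps)w_i}$, and $\zeta_i\ne0$ by \eqref{par}. If $\ell_i=\ell_j$, then \eqref{hyp} gives $w_j/w_i\le(\rho+c_1\eps)/(\rho-c_1\eps)\le\frac53$. Consequently,
\begin{equation}\label{mult}
\hbox{no value occurs more than $2/\eps$ times among $\eta_1,\ldots,\eta_m$.}
\end{equation}

We work in the group $G=\mathbb G_{\rm m}^d\times\mathbb G_{\rm m}^d\times\mathbb G_{\rm a}^m$, of dimension $\nu=m+2d\le2m$, with coordinates $(x,x',X)$. We call its group law the sum. Write $w=(w_1,\ldots,w_m)$, $\zeta=(\zeta_1,\ldots,\zeta_m)$, and
$$
S=\{(\sigma,\sigma',a\zeta):\sigma,\sigma'\in\Sigma,\ a\in\Z,\ 0\le a<K\}.
$$
This set has $K|\Sigma|^2$ elements. Let $S_\nu$ be the set of sums of $\nu$ elements of $S$. Euclidean division of the exponents $s_\tau$ by $K$ shows that
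\begin{equation}\label{sumset}
|S_\nu|\le\nu^{2d+1}K|\Sigma|^2.
\end{equation}
At a point $(\sigma,\sigma',a\zeta)$ of $S$ or of $S_\nu$, we use the local coordinates $(t,t',u)$ defined by
\begin{equation}\label{local}
x=\sigma\rme^t,\qquad x'=\sigma'\rme^{t'},\qquad
X_i=a\zeta_i+\omega\cdot t-\eta_i\,\omega\cdot t'+u_i.
\end{equation}
They are linear coordinates on the Lie algebra of $G$. Thus the local coordinates of a sum are the sums of the local coordinates.

The \emph{degree} of the monomial $x^hx'^{h'}X^{\bk}$, with non-negative exponents, is defined as $mK(|h|+|h'|)+w\cdot\bk$, where $|h|$ is the sum of the entries of $h$. The \emph{weight} of a monomial in $t,t',u$ is obtained by giving weight $m$ to each coordinate of $t$ and $t'$, and weight $w_i$ to $u_i$. For $H>0$, set
$$
\cM_H=\bigoplus_{s\in S}E[[t,t',u]]\big/(\hbox{monomials of weight}\ge\theta H).
$$

\begin{theorem}\label{interp}
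There are arbitrarily large integers $H$ for which the expansions \eqref{local} of the monomials of degree at most $H$ span $\cM_H$.
\end{theorem}

The proof needs three lemmas, in which we work over $\C$. Let $V$ be a subspace of $\C^m$, and view the coordinates $X_i$ as linear forms on $V$. Let $I^-(V)$ be the set of indices $i$ such that $X_i$ is not in the span of the $X_j$ with $j<i$. Define $I^+(V)$ in the same way with $j>i$. Both sets have $\dim V$ elements. Put $\Pi^\pm(V)=\prod_{i\in I^\pm(V)}w_i$.

\begin{lemma}\label{linear}
If $\dim V=f$ and exactly $z$ coordinates vanish identically on $V$, then $\Pi^+(V)/\Pi^-(V)\ge\theta_1^{-(m-f-z)}$.
\end{lemma}

\begin{proof}
For $1\le j<m$, let $F_j$ and $F'_j$ be the spans of $X_1,\ldots,X_j$ and of $X_{j+1},\ldots,X_m$ in the dual of $V$. The number of elements greater than $j$ is $\dim F'_j$ in $I^+(V)$, and $f-\dim F_j$ in $I^-(V)$. Hence
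$$
\frac{\Pi^+(V)}{\Pi^-(V)}=\prod_{j=1}^{m-1}\Bigl(\frac{w_{j+1}}{w_j}\Bigr)^{\dim(F_j\cap F'_j)}.
$$
There are $m-f-z$ indices $i\notin I^-(V)$ with $X_i\ne0$. Each of them satisfies $i\ge2$ and $X_i\in F_{i-1}\cap F'_{i-1}$. We conclude by \eqref{theta2}.
\end{proof}

\begin{lemma}\label{aux}
Let $Z$ be a coset of a connected algebraic subgroup of $G$ of positive dimension. For large $H$, there is a polynomial $P$, not identically zero on $Z$, with the following properties.

{\rm(i)} Its monomials $x^hx'^{h'}X^{\bk}$ satisfy $\nu mK(|h|+|h'|)+w\cdot\bk\le H$.

{\rm(ii)} At each point of $Z\cap S_\nu$, it agrees on $Z$ with a power series in $t,t',u$ all of whose monomials have weight at least $\theta_1H$.
\end{lemma}

\begin{proof}
The subgroup is a product $T\times V$ of a subtorus $T$, of dimension $g\le2d$, and a subspace $V$ of $\C^m$. Let $f$ and $z$ be as in Lemma \ref{linear}. Let $U\subset\C^m$ be the image of the Lie algebra of $T\times V$ under $u$, and put $f'=\dim U$. We have $V\subset U$, hence $I^+(V)\subset I^+(U)$.

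Choose $g$ of the coordinates $x,x'$ which are algebraically independent on $T$. Together with the $X_i$, $i\in I^-(V)$, they are algebraically independent on $Z$. As $H$ tends to infinity, the number of monomials in these variables which satisfy (i) is asymptotic to
$$
\frac{H^{g+f}}{(g+f)!\,(\nu mK)^g\,\Pi^-(V)}.
$$
As local coordinates on $Z$ we may take the $u_i$, $i\in I^+(U)$, together with $g+f-f'$ of the coordinates $t,t'$. So (ii) can be secured, at one point, by a number of linear conditions asymptotic to
$$
\frac{(\theta_1H)^{g+f}}{(g+f)!\,m^{g+f-f'}\,\Pi^+(U)}.
$$
By Lemma \ref{linear}, the quotient of the first quantity by the second is at least
$$
\Gamma=(\nu K)^{-g}\,(w_1/m)^{f'-f}\,\theta_1^{-(m-z)}.
$$
It suffices to check that $\Gamma>|Z\cap S_\nu|$.

Suppose first that $g=0$ and $z>0$. Then $x$, $x'$, and some $X_i$ are constant on $Z$. Since $\zeta_i\ne0$, the coset $Z$ contains at most one point of $S_\nu$. On the other hand, $\Gamma>1$ because $m-z\ge f\ge1$.

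In all the other cases we claim that
\begin{equation}\label{claim}
(w_1/m)^{f'-f}\,\theta_1^{-(m-z)}\ge\theta^{-m}/4.
\end{equation}
This is clear if $z=0$, and it follows from \eqref{w1} if $f'>f$. There remains the case where $g\ge1$ and $U=V$. Take a non-zero rational vector $(t,t')$ in the Lie algebra of $T$. Then $V$ contains the vector $(\omega\cdot t-\eta_i\,\omega\cdot t')_{1\le i\le m}$. Since $\omega$ is a basis of $E$ over $\Q$, the numbers $\omega\cdot t$ and $\omega\cdot t'$ are not both zero. By \eqref{mult}, we get $z\le2/\eps$. Thus $\theta_1^z\ge\rme^{-2c_1}\ge\frac12$, which proves \eqref{claim}.

Finally, \eqref{claim}, \eqref{theta}, \eqref{par}, and \eqref{sumset} give
\[
\Gamma\ge\tfrac14\nu^{-2d}m^{4d+2}K|\Sigma|^2>\nu^{2d+1}K|\Sigma|^2\ge|S_\nu|.\qedhere
\]
\end{proof}

Let $\mathcal C$ be an irreducible closed curve in $G$ which meets $S$, and let $\widetilde{\mathcal C}$ be its smooth projective model. For a point $Q$ of $\widetilde{\mathcal C}$, set
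$$
D_Q=\max_{l,i}\Bigl\{0,\,-\frac{{\rm ord}_Q\,x_l}{mK},\,-\frac{{\rm ord}_Q\,x'_l}{mK},\,-\frac{{\rm ord}_Q\,X_i}{w_i}\Bigr\}.
$$
If $Q$ lies above a point of $S$, use the coordinates \eqref{local} at this point and set
$$
\mu_Q=\min_{l,i}\Bigl\{\frac{{\rm ord}_Q\,t_l}m,\,\frac{{\rm ord}_Q\,t'_l}m,\,\frac{{\rm ord}_Q\,u_i}{w_i}\Bigr\}.
$$
This number is finite and positive. Write $D(\mathcal C)=\sum D_Q$ and $\mu(\mathcal C)=\sum\mu_Q$.

\begin{lemma}\label{curve}
We have $D(\mathcal C)\ge\theta_1\mu(\mathcal C)$.
\end{lemma}

\begin{proof}
After translating $\mathcal C$ so that it contains the identity, the closures of its successive sums form an increasing chain of irreducible varieties. The chain is stationary from the $\nu$-th term on, and its limit is a subgroup. Hence the closure $Z$ of the image of the sum map $\mathcal C^\nu\to G$ is a coset as in Lemma \ref{aux}. Let $P$ and $H$ be given by that lemma, and let $F\ne0$ be the pull-back of $P$ to $\mathcal C^\nu$.

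For a non-zero function $\varphi$ on $\mathcal C$ which is a polynomial in $x,x',X$, put
$$
\deg\varphi=\max_{D_Q>0}\frac{-{\rm ord}_Q\,\varphi}{D_Q},\qquad
o(\varphi)=\min_{Q\ {\rm above}\ S}\frac{{\rm ord}_Q\,\varphi}{\mu_Q}.
$$
Both numbers are non-negative. Since $\varphi$ has as many zeros as poles,
\begin{equation}\label{zp}
o(\varphi)\,\mu(\mathcal C)\le(\deg\varphi)\,D(\mathcal C).
\end{equation}
The functions with $\deg\varphi\le H$, together with $0$, form a finite-dimensional space, filtered by $\deg$ and by $o$. Choose a basis compatible with both filtrations. By (i), the function $F$ is a linear combination, with non-zero coefficients, of distinct products $\varphi_1\otimes\cdots\otimes\varphi_\nu$ of basis elements with $\sum_j\deg\varphi_j\le H$. Among these products choose one for which $\sum_jo(\varphi_j)$ is minimal, and put $o_j=o(\varphi_j)$.

Let $z_Q$ be a local parameter at $Q$. For a real number $y$, let $\Lambda_y(\varphi)$ be the family, indexed by the points $Q$ above $S$, of the coefficients of $z_Q^{y\mu_Q}$ in $\varphi$. A coefficient with non-integral exponent is read as $0$. The linear map $\Lambda_y$ kills the basis elements with $o(\varphi)>y$ and is injective on the span of those with $o(\varphi)=y$. By minimality, $\Lambda_{o_1}\otimes\cdots\otimes\Lambda_{o_\nu}$ kills all the products occurring in $F$ except those with orders exactly $o_1,\ldots,o_\nu$, and it is injective on the span of the latter. Therefore there are points $Q_1,\ldots,Q_\nu$ above $S$ such that the expansion of $F$ at $(Q_1,\ldots,Q_\nu)$ contains the monomial $\prod_jz_j^{o_j\mu_{Q_j}}$. Here $z_j$ denotes $z_{Q_j}$ on the $j$-th factor.

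Give $z_j$ the weight $1/\mu_{Q_j}$, so that this monomial has weight $\sum_jo_j$. Local coordinates add under the sum map. Hence the pull-back of each of the coordinates $t,t',u$ only involves monomials whose weight is at least that of this coordinate. By (ii) and \eqref{zp}, we obtain
\[
\theta_1H\le\sum_jo_j\le H\,D(\mathcal C)/\mu(\mathcal C).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{interp}]
It suffices to prove the statement over $\C$. Let $H_0$ be a common multiple of $mK,w_1,\ldots,w_m$. The monomials of degree at most $H_0$ embed the affine space $\mathbb A^\nu\supset G$ in a projective space. Let $\mathcal X$ be the closure of the image and $\cL$ the hyperplane class. Let $\cJ$ be the ideal sheaf on $\mathcal X$ which is trivial outside $S$ and whose completion at each point of $S$ is generated by the $t_l^{H_0/m}$, the $(t'_l)^{H_0/m}$, and the $u_i^{H_0/w_i}$. Let $\psi:\mathcal X'\to\mathcal X$ be the blow-up of $\cJ$, with exceptional divisor $\mathcal F$.

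On the strict transform of the closure of a curve $\mathcal C$ as above, $\psi^*\cL$ has degree $H_0D(\mathcal C)$ and $\mathcal F$ has degree $H_0\mu(\mathcal C)$. Any other irreducible curve in $\mathcal X'$ is either disjoint from $\mathcal F$ or contracted by $\psi$, and in the latter case $-\mathcal F$ has positive degree on it. Thus $\psi^*\cL-\theta_1\mathcal F$ is nef, by Lemma \ref{curve}. Since $\psi^*\cL-y\mathcal F$ is ample for small positive $y$, and $0<\theta<\theta_1$, the class $\psi^*\cL-\theta\mathcal F$ is ample \cite[Corollary 1.4.10]{Laz}.

Let $q$ be a large integer with $q\theta\in\Z$. By \cite[Lemma 5.4.24]{Laz}, which gives the first equality below for all large powers of $\cJ$, and by Serre's vanishing theorem,
$$
H^1\bigl(\mathcal X,\cJ^{q\theta}(q\cL)\bigr)=H^1\bigl(\mathcal X',\mathcal O(q\psi^*\cL-q\theta\mathcal F)\bigr)=0.
$$
So the global sections of $q\cL$ map onto $\mathcal O_{\mathcal X}/\cJ^{q\theta}$. For large $q$ these sections come from forms of degree $q$ on the projective space, hence are polynomials of degree at most $H=qH_0$. Since the elements of $\cJ^{q\theta}$ only involve monomials of weight at least $\theta H$, the theorem follows.
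\end{proof}

From now on, $H$ is as in Theorem \ref{interp} and is large in terms of all the preceding parameters. The dimension of $\cM_H$ is
\begin{equation}\label{N}
N=(1+o(1))\,\frac{K|\Sigma|^2(\theta H)^\nu}{\nu!\,m^{2d}\,w_1\cdots w_m}.
\end{equation}
Determinants of $N$ elements of $\cM_H$ are taken with respect to its monomial basis. Choose monomials $x^{h_j}x'^{h'_j}X^{\bk_j}$, $1\le j\le N$, of degree at most $H$, whose determinant $\Delta\in E$ is non-zero. Observe that
\begin{equation}\label{sizes}
K(|h_j|+|h'_j|)\le H/m,\qquad L\,|\bk_j|\le LH/w_1\le H/m.
\end{equation}

Let $\cU$ be the subalgebra of $\cM_H\otimes_E\C$ formed by the elements which do not involve $u$. For $f_1,\ldots,f_N,A_1,A_2,A_3$ in $\cU$, consider the polynomial
\begin{equation}\label{Phi}
\Phi=\det\Bigl(f_j\prod_{i=1}^m(u_i+Y_{1i}A_1+Y_{2i}A_2+Y_{3i}A_3)^{k_{ji}}\Bigr)_{1\le j\le N}
\end{equation}
in $3m$ indeterminates $Y_{li}$, where $\bk_j=(k_{j1},\ldots,k_{jm})$. To a monomial $\prod Y_{li}^{e_{li}}$ we attach the three numbers
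$$
y_l=\frac m{NH}\sum_{i=1}^mw_ie_{li},\qquad l=1,2,3.
$$

\begin{lemma}\label{support}
Let $R\ge1$ be independent of $H$, and let $J\subset\{1,\ldots,N\}$ have at least $(1-\frac1m)N$ elements. Every monomial occurring in $\Phi$ has the following properties.

{\rm(a)} We have $y_1+y_2+y_3\ge L+2\log\kappa-O(\cE)$.

{\rm(b)} If the $f_jA_1^e$, with $j\in J$ and $0\le e\le H$, span a space of dimension at most $R\,(H/(mK))^{2d}$, then $y_1\le\log R+O(\cE)$.

{\rm(c)} If the $f_jA_1^eA_2^{e'}$, with $j\in J$ and $0\le e,e'\le H$, span a space of dimension at most $R\,(H/(mK))^{2d}$, then $y_1+y_2\le\log R+O(\cE)$.
\end{lemma}

\begin{proof}
Let $(\bk'_j)_{j\in J}$ be a family in $\Z_{\ge0}^m$ in which no vector occurs more than $R\,(H/(mK))^{2d}$ times. We first show that
\begin{equation}\label{count}
\sum_{j\in J}w\cdot\bk'_j\ge NH\Bigl(1-\frac{\log R+O(\cE)}m\Bigr).
\end{equation}
For fixed $y>0$, the number of vectors $\bk$ with $w\cdot\bk\le yH$ is asymptotic to $(yH)^m/(m!\,w_1\cdots w_m)$. By \eqref{N} and \eqref{theta}, the number of $j\in J$ with $w\cdot\bk'_j\le yH$ is then at most
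$$
(1+o(1))\,\frac{\nu!}{m!}\cdot\frac{Ry^mN}{K\kappa^2\theta^\nu}\le m^{c_3}Ry^mN,
$$
where $c_3$ depends only on $d$. Choose $y$ with $m^{c_3}Ry^m=1/m$. The sum in \eqref{count} is then at least $(1-\frac2m)NyH$. As $y\ge1+\log y$ and $\log m\le\cE$, this proves \eqref{count}.

Give $Y_{li}$ the weight $w_i$. In the matrix \eqref{Phi}, an entry of the $j$-th column is homogeneous of weight $w\cdot\bk_j$ minus the weight of the $u$-part of the monomial indexing its row. The latter weight is less than $\theta H$. No vector occurs more than $(H/(mK)+1)^{2d}$ times among the $\bk_j$, so \eqref{count} applies to them with $R=2$. Thus $y_1+y_2+y_3\ge m(1-\theta)-O(\cE)$. By \eqref{theta2} and \eqref{theta},
$$
m(1-\theta)\ge(1-c_1\eps)\log(\theta^{-m})\ge(1-c_1\eps)(L+2\log\kappa).
$$
Since $\log\kappa\le2dL$, we get (a).

For (b), expand the $j$-th column in the variables $Y_{1i}$. It becomes a sum, over $\bk'\le\bk_j$, of integer multiples of
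$$
Y_1^{\bk_j-\bk'}\,f_jA_1^{|\bk_j-\bk'|}\prod_i(u_i+Y_{2i}A_2+Y_{3i}A_3)^{k'_i}.
$$
By multilinearity, $\Phi$ is a sum of determinants indexed by the choices $(\bk'_j)_{1\le j\le N}$. If the same vector is chosen for more than $R\,(H/(mK))^{2d}$ indices in $J$, then the corresponding columns are linearly dependent. So \eqref{count} holds for every non-zero term. The weight of such a term in the variables $Y_{1i}$ is $\sum_jw\cdot(\bk_j-\bk'_j)$, and $w\cdot\bk_j\le H$. This gives (b). For (c), expand in the $Y_{1i}$ and the $Y_{2i}$ together, leaving the factor $\prod_i(u_i+Y_{3i}A_3)^{k'_i}$, and argue in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dioph}]
We bound $\Delta$ at all the places of $E$, in three steps, and then apply the product formula. For a prime ideal $\mathfrak p$ above $p$, the absolute value $|\cdot|_{\mathfrak p}$ extends the usual $p$-adic one, and we set $n_{\mathfrak p}=[E_{\mathfrak p}:\Q_p]/d$. We regard $a$, $\sigma$, and $\sigma'$ as functions on $S$.

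\medskip

Step 1. The primes not dividing $b$.

Write $\log(1+y)=B_i(y)+B_i^*(y)$, where $B_i$ collects the terms in $y^e$ with $e\le w_i/m$. The substitution
$$
t\mapsto\log(1+t),\quad t'\mapsto\log(1+t'),\quad
u_i\mapsto u_i-\omega\cdot B_i^*(t)+\eta_i\,\omega\cdot B_i^*(t')
$$
adds to each variable only terms of larger weight. It therefore induces an automorphism of $\cM_H$ of determinant $1$. It transforms the $j$-th column of $\Delta$ into
$$
\sigma^{h_j}\sigma'^{h'_j}(1+t)^{h_j}(1+t')^{h'_j}
\prod_i\bigl(a\zeta_i+\omega\cdot B_i(t)-\eta_i\,\omega\cdot B_i(t')+u_i\bigr)^{k_{ji}}.
$$
The coefficients of $B_i$ have the common denominator ${\rm lcm}(1,\ldots,\lfloor w_i/m\rfloor)=\rme^{O(w_i/m)}$. The coordinates of the elements of $\Sigma$ have a common denominator $\rme^{O(K)}$. By \eqref{sizes} and $w\cdot\bk_j\le H$, the column becomes integral at all the primes not dividing $b$ after multiplication by a positive integer of size $\rme^{O(H/m)}$. Hence
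\begin{equation}\label{step1}
\frac m{NH}\sum_{\mathfrak p\nmid b}n_{\mathfrak p}\log|\Delta|_{\mathfrak p}\le O(1).
\end{equation}

\medskip

Step 2. The primes dividing $b$.

By \eqref{local}, the number $\Delta$ is the value of \eqref{Phi} for
$$
f_j=x^{h_j}x'^{h'_j},\quad(A_1,A_2,A_3)=(a,\ \omega\cdot t',\ \omega\cdot t),\quad
(Y_{1i},Y_{2i},Y_{3i})=(\zeta_i,-\eta_i,1).
$$
As $a$ takes only $K$ values, Lemma \ref{support}(b) applies with $R=2K$. Each $f_jA_1^eA_2^{e'}$ is the product of $x^{h_j}$, a function of $a$, and a series in $t'$ whose coefficients depend only on $\sigma'$. Such products span a space of dimension at most
$$
(H/(mK)+1)^d\cdot K\cdot|\Sigma|\,(H/m+1)^d.
$$
So Lemma \ref{support}(c) applies with $R=2K\kappa$. For every monomial of $\Phi$ we have in particular $y_2=O(L)$, and therefore
$$
y_1+(\rho+c_1\eps)y_2=(1-\rho)y_1+\rho(y_1+y_2)+O(\cE)\le L+\rho\log\kappa+O(\cE).
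$$

Let $\mathfrak p$ divide $b$. Only monomials in $t,t'$ of ordinary degree less than $H/m$ occur in $\cM_H$, and $|1/e!|_{\mathfrak p}\le p^e$. In view of \eqref{sizes}, the coefficients of $\Phi$ have $\mathfrak p$-adic absolute value at most $\rme^{O(NH/m)}$. Furthermore, $|\zeta_i|_{\mathfrak p}\le|b|_{\mathfrak p}^{-w_i}$ and $|\eta_i|_{\mathfrak p}\le|b|_{\mathfrak p}^{-(\rho+c_1\eps)w_i}$. Since $\sum_{\mathfrak p\mid b}n_{\mathfrak p}\log|b|_{\mathfrak p}=-\log b$, we obtain
\begin{equation}\label{step2}
\frac m{NH}\sum_{\mathfrak p\mid b}n_{\mathfrak p}\log|\Delta|_{\mathfrak p}\le(L+\rho\log\kappa)\log b+O(\cE).
\end{equation}

\medskip

Step 3. The archimedean places.

Fix $\tau\in{\rm Gal}(E/\Q)$. In this step we embed $E$ in $\C$ by means of $\tau$, so that Lemma \ref{pres} reads $\exp(\lambda_\tau)=\gamma_\tau$ and $\omega\cdot\lambda_\tau=\xi$. Set
$$
z=a\lambda_\tau+t,\quad z'=a\lambda_\tau+t',\quad
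\sigma_0=\sigma\gamma_\tau^{-a},\quad\sigma'_0=\sigma'\gamma_\tau^{-a}.
$$
The functions $\sigma_0$ and $\sigma'_0$ take their values in $\Sigma\cup\gamma_\tau^{-K}\Sigma$, which has at most $2|\Sigma|$ elements. Now \eqref{local} becomes
$$
x=\sigma_0\rme^z,\qquad x'=\sigma'_0\rme^{z'},\qquad
X_i=u_i+\omega\cdot z-\eta_i\,\omega\cdot z'+\delta_ia.
$$
Thus $\tau(\Delta)$ is the value of \eqref{Phi} for
$$
f_j=x^{h_j}x'^{h'_j},\quad(A_1,A_2,A_3)=(\omega\cdot z,\ \omega\cdot z',\ a),\quad
(Y_{1i},Y_{2i},Y_{3i})=(1,-\eta_i,\delta_i).
$$
We truncate the exponentials. Put
$$
g_h=\sigma_0^h\sum_{e=0}^{m^2H}\frac{(h\cdot z)^e}{e!},
$$
define $g'_h$ in the same way from $\sigma'_0$ and $z'$, and write $f_j=g_{h_j}g'_{h'_j}+f_j^*$. By multilinearity, $\Phi=\sum_J\Phi_J$. Here $J$ runs through the subsets of $\{1,\ldots,N\}$, and $\Phi_J$ is obtained by replacing $f_j$ with $g_{h_j}g'_{h'_j}$ for $j\in J$ and with $f_j^*$ for $j\notin J$.

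Define the norm of an element of $\cU$ as the maximum, over the points of $S$, of the sum of the absolute values of its coefficients. This norm is submultiplicative. By \eqref{sizes}, the norms of $h_j\cdot z$ and $h'_j\cdot z'$ are $O(H/m)$, and that of $g_{h_j}g'_{h'_j}$ is at most $\rme^{O(H/m)}$. Since $\sum_{e>q}y^e/e!\le\exp(3y-q)$ for $y\ge0$, the norm of $f_j^*$ is at most $\exp(-m^2H+O(H/m))$. The $A_l$ have norm $O(K)$, and $\log N!=o(NH)$ by \eqref{N}. Consequently, the sum of the absolute values of the coefficients of $\Phi_J$ is at most
\begin{equation}\label{length}
\exp\bigl(-(N-|J|)m^2H+O(NH/m)\bigr).
\end{equation}

Suppose that $|J|\ge(1-\frac1m)N$. For $e\le H$, the element $g_hA_1^e$ is a function of $\sigma_0$ times a polynomial in $z$ of ordinary degree at most $(m^2+1)H$. These elements span a space of dimension at most
$$
2|\Sigma|\bigl((m^2+1)H+1\bigr)^d=O(m^{3d}\kappa)\,(H/(mK))^d.
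$$
The same holds for the $g'_hA_2^e$, and there are at most $(H/(mK)+1)^d$ distinct elements $g'_{h'_j}$. So Lemma \ref{support} applies to $\Phi_J$, with $R=O(m^{3d}\kappa)$ in (b) and $R=O(m^{6d}\kappa^2)$ in (c). Every monomial of $\Phi_J$ therefore satisfies
$$
y_1\le\log\kappa+O(\cE),\qquad y_1+y_2\le2\log\kappa+O(\cE).
$$
Recall that $\eta_i\le b^{-(\rho-c_1\eps)w_i}$ and $|\delta_i|\le b^{-(1+\eps)w_i}$. At our point the monomial has absolute value at most $b^{yNH/m}$, where, by Lemma \ref{support}(a),
\begin{align*}
y&=-(\rho-c_1\eps)y_2-(1+\eps)y_3\\
&=\rho y_1+(1+\eps-\rho)(y_1+y_2)-(1+\eps)(y_1+y_2+y_3)+O(\cE)\\
&\le-(1+\eps)L-\rho\log\kappa+O(\cE).
\end{align*}

Suppose now that $|J|<(1-\frac1m)N$. All the $Y_{li}$ have absolute value at most $1$ at our point. By \eqref{length}, the value of $\Phi_J$ there is at most $\exp((-m^2+O(1))NH/m)$ in absolute value. This is stronger than the bound in the preceding case, up to the error term, because $L+\log\kappa=O(m)$.

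Adding the contributions of the $2^N$ sets $J$, we get
\begin{equation}\label{step3}
\frac m{NH}\log|\tau(\Delta)|\le-\bigl((1+\eps)L+\rho\log\kappa\bigr)\log b+O(\cE).
\end{equation}

\medskip

Step 4. Conclusion.

Since $\Delta\ne0$, the product formula gives
$$
\frac1d\sum_\tau\log|\tau(\Delta)|+\sum_{\mathfrak p}n_{\mathfrak p}\log|\Delta|_{\mathfrak p}=0.
$$
We insert \eqref{step1}, \eqref{step2}, and \eqref{step3}. The terms involving $\rho$ cancel, and we are left with
$$
\eps L\log b\le O(\cE)=O(c_1\eps L).
$$
The implied constant does not depend on $c_1$, $A$, $\eps$, or $\rho$. For $c_1$ small enough, this is the desired contradiction.
\end{proof}

It remains to convert repetitions into approximations. We say that an integer $s\ge0$ is \emph{$n$-repeated} if $a_{s+1}\ldots a_{s+n}=a_{r+1}\ldots a_{r+n}$ for some $r$ with $0\le r<s$.

\begin{lemma}\label{repet}
If $s$ is $n$-repeated, then there are integers $w,\ell$ such that
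$$
s\le w<s+\frac n4,\qquad\frac n4\le\ell\le w,\qquad\bigl\|(b^w-b^{w-\ell})\xi\bigr\|\le b^{-3n/4}.
$$
\end{lemma}

\begin{proof}
Let $\ell$ be the least multiple of $s-r$ which is at least $n/4$, and set $w=r+\ell$. Then $0\le w-s<n/4$. The word $a_{r+1}\ldots a_{s+n}$ has period $s-r$, hence also period $\ell$. So the fractional parts of $b^r\xi$ and $b^w\xi$ have the same first $s+n-w>3n/4$ digits.
\end{proof}

\noindent{\it Proof of Theorems \ref{main} and \ref{rep}.}

The functions $p(\cdot,\xi,b)$ and $r(\cdot,\xi,b)$ are non-decreasing. After replacing $C$ by $\lceil2C\rceil$, we may therefore assume that $C$ is an integer and count only the powers $n=2^j$ with $p(n,\xi,b)\le Cn$, respectively with $r(n,\xi,b)\le Cn$. Set $\eps=1/(24C)$.

The interval $[\eps,1]$ is covered by $O(C)$ intervals $[\rho-c_1\eps,\rho+c_1\eps]$ with $\rho\in[\eps,1]$. Call a pair of positive integers $(w,\ell)$ \emph{good} if
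$$
\eps w\le\ell\le w\quad\hbox{and}\quad\bigl\|(b^w-b^{w-\ell})\xi\bigr\|\le b^{-\eps w}.
$$
By Theorem \ref{dioph}, a sequence of good pairs in which $w$ grows at least by the factor $1+\eps$ at each step has $O(C^3\log C)$ terms.

Assume that $p(n,\xi,b)\le Cn$. Then at most $Cn$ integers $s\ge0$ are not $n$-repeated. So at least $C$ of the $2C$ intervals
$$
[2in,(2i+1)n),\qquad C\le i<3C,
$$
contain an $n$-repeated integer. Lemma \ref{repet} provides $C$ pairs $(w,\ell)$ with $2Cn\le w<6Cn$, whose first entries differ by at least $3n/4$. Since $\eps w\le n/4$, these pairs are good and their first entries grow at least by the factor $1+\eps$. Pairs coming from $n$ and from some $n'\ge4n$ have first entries in a ratio at least $\frac43$. Hence, if $M$ powers of $2$ satisfy $p(n,\xi,b)\le Cn$, then by keeping the exponents of one parity we obtain a sequence as above with at least $CM/2$ terms. Thus $M=O(C^2\log C)$.

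This proves the first assertion of Theorem \ref{main}, and \eqref{super} follows at once. Let $q$ be a large integer and take for $C$ a small constant times $(q/\log q)^{1/2}$. Then at most $q/4$ dyadic intervals are exceptional. So $p(2^j,\xi,b)>C2^j$ for some $j$ between $q/2$ and $q$, which gives \eqref{half}. Next, let $0<\eta<\frac12$ and take $C=q^\eta$. The integers $n\le2^q$ with $p(n,\xi,b)\le n(\log n)^\eta$ lie in $O(q^{2\eta}\log q)=o(q)$ dyadic intervals. They therefore form a set of logarithmic density zero.

Finally, assume that $r(n,\xi,b)\le Cn$. Then some $s\le(C-1)n$ is $n$-repeated, and Lemma \ref{repet} gives a good pair with $n/4\le w\le Cn$. Pairs coming from $n$ and from some $n'\ge8Cn$ have first entries in a ratio at least $2$. Splitting the exponents $j$ into $O(\log C)$ residue classes, we find that $O(C^3(\log C)^2)$ powers of $2$ satisfy $r(n,\xi,b)\le Cn$. This proves Theorem \ref{rep}. \qed

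\bigskip

\noindent{\it Additional comments.}

The constants in Theorems \ref{main}, \ref{rep}, and \ref{dioph} can be computed from $b$ and \eqref{form}. However, the proof bounds the number of exceptional intervals and not their position. It gives no rate in \eqref{super} that is valid for every large $n$.

The method does not apply to $\rme$, the other main example of \cite{BK17}. Step 3 uses the $K$ multiples $a\lambda_\tau$ of a logarithm, at which the relevant values $a\xi$ have approximations sharing one denominator. For $\rme$ the corresponding values are the powers $\rme^a$, and raising an approximation to the power $a$ enlarges its denominator too much.

\end{document}
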